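\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand\Fs{\mathcal F^s}
\newcommand\Fc{\mathcal F^c}
\newcommand\Fu{\mathcal F^u}
\newcommand\Fcs{\mathcal F^{cs}}
\newcommand\Fcu{\mathcal F^{cu}}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\loc{{\mathrm{loc}}}
\newcommand\htop{h_{\mathrm{top}}}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\supp{supp}
\newcommand\step[2]{\medbreak\noindent{\bf Step #1.} \emph{#2}\smallbreak}

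\begin{document}

\title[Maximal entropy for $C^1$ flow-type diffeomorphisms]{Measures of maximal entropy of $C^1$ diffeomorphisms near time-one maps of transitive Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the strong bundles of a transitive Anosov flow are not jointly integrable, then every $C^1$ diffeomorphism close to its time-one map satisfies a dichotomy. Either it is the time-one map of a continuous flow and has a unique measure of maximal entropy, or it has exactly two ergodic measures of maximal entropy, which are hyperbolic and exponentially mixing. In both cases these measures are Bernoulli. For jointly integrable flows the statement is false.

We deduce this from a classification of the measures of maximal entropy of $C^1$ discretized Anosov flows with transitive center flow. It covers all those whose center flow is not a suspension, and all accessible ones.
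\end{abstract}

\maketitle

\section{Introduction}

Margulis \cite{Ma} described the measure of maximal entropy of an Anosov flow $\varphi^t$ through measures on the unstable leaves which the flow dilates at a constant rate. Buzzi, Fisher and Tahzibi \cite{BFT} carried this description over to some perturbations of $\varphi^1$. They found a $C^1$-open set accumulating on $\varphi^1$ whose $C^2$ elements have either only nonhyperbolic MMEs\footnote{An MME is an ergodic invariant probability measure of maximal entropy.} or exactly two MMEs, both hyperbolic. This set comes from a perturbation that makes both strong foliations minimal, and it need not be a neighborhood of $\varphi^1$.

In this paper we remove both the perturbation and the $C^2$ assumption, and we determine the flows for which this is possible.

\begin{theorem}\label{thm-main}
Let $\varphi^t$ be a transitive $C^2$ Anosov flow on a closed connected manifold. If $E^s\oplus E^u$ is not integrable, then $\varphi^1$ has a neighborhood $\mathcal U$ in $\mathrm{Diff}^1(M)$ such that every $f\in\mathcal U$ satisfies exactly one of the following:
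\begin{enumerate}
\item $f$ is the time-one map of a continuous flow orbit equivalent to $\varphi$, and it has a unique MME, which is Bernoulli and has zero center exponent;
\item $f$ has exactly two MMEs, one with negative and one with positive center exponent, and both are Bernoulli and exponentially mixing.
\end{enumerate}
If $E^s\oplus E^u$ is integrable, then every $C^1$-neighborhood of $\varphi^1$ contains diffeomorphisms with arbitrarily many hyperbolic MMEs.
\end{theorem}

Here $\mu$ is \emph{exponentially mixing} if for each $0<\vartheta<1$ there are $C$ and $q<1$ such that, for all $\vartheta$-H\"older functions $v,w$ and all $n\ge0$,
$$\Big|\int v\circ f^n\cdot w\,d\mu-\int v\,d\mu\int w\,d\mu\Big|\le Cq^n\|v\|_\vartheta\|w\|_\vartheta .$$

Theorem~\ref{thm-main} follows from Theorem~\ref{thm-class}, which is not perturbative and also counts the MMEs when there are more than two.

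\subsection*{Related results}
When the center leaves form a circle bundle, the MMEs of smooth accessible systems were classified in \cite{RHRHTU} and studied further in \cite{UVY}. Gan, Tong and Yang \cite{GTY} extended these results to $C^1$ diffeomorphisms by proving a $C^1$ Ledrappier--Young formula.

For noncompact center leaves, Crovisier and Poletti \cite{CP} proved an invariance principle. They deduced that, for accessible $C^2$ discretized Anosov flows with both strong foliations minimal, a nonhyperbolic MME is unique and forces $f$ to be the time-one map of a topological flow. Their Questions 1, 2 and 4 ask whether the resulting dichotomy holds on a full neighborhood of $\varphi^1$ when $\varphi$ is not a suspension, whether it holds for discretized Anosov flows, and whether the nonhyperbolic MME is Bernoulli. We answer the first and the last positively. The second has a positive answer when the center flow is transitive and not a suspension, and neither condition can simply be dropped (Section~\ref{s-flows}). We also answer Question~4 of \cite{BFT} on exponential mixing, and the part of its Question~1 which assumes one minimal strong foliation.

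Buzzi, Crovisier, Poletti and Tahzibi have announced \cite{BCPT} a dichotomy for ``irreducible'' discretized Anosov flows, with two hyperbolic and exponentially mixing MMEs on a $C^1$-open and $C^\infty$-dense set. We know this work only from seminar abstracts, which give neither the regularity nor the definition of irreducibility. It very likely contains the dichotomy for smooth diffeomorphisms whose center flow is transitive and not a suspension, and we claim no priority for that case. The abstracts do not mention $C^1$ diffeomorphisms, the Bernoulli property of the nonhyperbolic MME, or a count of the MMEs beyond the dichotomy.

\subsection*{Strategy of proof}
In the $C^1$ category the stable holonomy need not be absolutely continuous, and the usual symbolic dynamics and strong positive recurrence theory \cite{BCS} are not available. We build Margulis measures on the strong unstable leaves as Hausdorff-type measures, and we average over the scale used in their definition. This average is exactly invariant under holonomies along which orbits are asymptotic.

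An MME with nonpositive center exponent has these measures as unstable conditionals. There are then two cases. If some invariant measure has Margulis conditionals along both strong foliations, its center conditionals parametrize a flow whose time-one map is $f$. Otherwise the center is contracted on average along every unstable leaf, which gives finiteness and exponential mixing. One coupling argument yields uniqueness and the Bernoulli property in both cases.

\subsection*{The use of Margulis conditionals}
The Hausdorff-type construction is due to Hamenst\"adt \cite{Ham} and Hasselblatt \cite{Has}. It was developed for partially hyperbolic systems with nonexpanding center in \cite{CPZ}. See \cite{BSYY} for another $C^1$ construction on one-dimensional leaves. We identify the conditionals by Ledrappier's convexity argument \cite{L}, as in \cite{BFT}. Lemma~\ref{lem-LY} is a special case of the results of \cite{LY,GTY}, and the first two steps of Section~\ref{s-rigid} are a form of the invariance principle of \cite{AV,CP}. We include direct proofs. The coupling and the stopping times of Section~\ref{s-hyp} are modeled on Dolgopyat's work on mostly contracting systems \cite{D}.

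\subsection*{Questions}
Our classification leaves out the degenerate diffeomorphisms defined in Section~\ref{s-results}, which can have infinitely many MMEs. We do not know the answer to the following.

\begin{question}
Can a topologically transitive degenerate diffeomorphism have more than two MMEs?
\end{question}

\section{Background}

\subsection{Flow-type diffeomorphisms}
Let $M$ be a closed connected Riemannian manifold. A $C^1$ diffeomorphism $f$ is \emph{flow-type} if:
\begin{enumerate}[(I)]
\item it is strongly partially hyperbolic, $TM=E^s\oplus E^c\oplus E^u$, with three nontrivial bundles and $\dim E^c=1$;
\item there are invariant foliations $\Fcs,\Fcu$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$;
\item their intersection $\Fc$ is oriented, and its unit speed flow $\Phi$, the \emph{center flow}, satisfies $f(x)=\Phi^{\tau(x)}(x)$ for a continuous function $\tau>0$.
\end{enumerate}
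This is \cite[Definition 3.1]{BFT} without the requirement of a compact leaf. These maps are also called discretized Anosov flows \cite{Mar}. The inverse and the iterates of $f$ are flow-type. We say that $\Phi$ is a \emph{suspension} if it is orbit equivalent to the suspension of a homeomorphism. This holds if some continuous map $M\to\RR/\ZZ$ increases along orbits at a rate bounded below.

We choose the metric so that $Df|E^s$ and $Df^{-1}|E^u$ have norm at most $\sigma<1$. We rescale it so that balls of radius $100$ lie in charts where the foliations have a local product structure. Distances, balls and diameters inside leaves of the strong unstable foliation $\Fu$ are written $d_u$, $B^u$ and $\diam$. A \emph{minimal set} of $\Fu$ is a minimal nonempty closed union of leaves; it need not be $f$-invariant. We write $S_ng=\sum_{j<n}g\circ f^j$ and $\lambda^c$ for the center exponent. The letter $C$ denotes constants that may change from line to line.

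\begin{lemma}\label{lem-center}
\begin{enumerate}[(a)]
\item The iterates of center arcs of length at most $\ell$ have length bounded in terms of $\ell$.
\item Let $c\ge0$ and let $g>\log\|Df|E^c\|+c$ be continuous. There is $\delta>0$ with the following property. If $S_jg(z)\le L$ for $0\le j\le n$ and $I$ is a center arc through $z$ of length $\ell\le\delta e^{-L}$, then $f^jI$ has length at most $\ell e^{L-cj}$ for $0\le j\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{fundamental arcs} $\Phi^{[0,\tau(x)]}(x)$ are permuted by $f$, and their lengths lie between two positive constants. This gives (a). For (b), choose $\delta$ so that $\log\|Df|E^c_y\|\le g(z)-c$ whenever $d(y,z)\le\delta$. By induction $f^jI$ has length at most $\ell e^{S_jg(z)-cj}\le\delta$.
\end{proof}

\subsection{Holonomies}
A \emph{$cs$-path of size at most $L$} is a concatenation of at most $L$ center or stable arcs of length at most $1$. A \emph{$cs$-holonomy of size at most $L$} is a homeomorphism $\cH$ between open subsets of unstable leaves, together with a continuous family of such paths $\gamma_z$ from $z$ to $\cH(z)$.

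A \emph{box} is an open set $V$ identified with $T\times P$ by $(y,z)\mapsto\Fu_\loc(y)\cap\Fcs_\loc(z)$, where $T$ and $P$ are small discs through a common point in leaves of $\Fcs$ and $\Fu$. It has $u$-plaques $P_y=\{y\}\times P$ and $cs$-plaques $T\times\{z\}$. The projection $\pi:V\to P$ restricts on each $u$-plaque to a $cs$-holonomy, whose paths consist of a center arc followed by a stable arc.

\begin{lemma}\label{lem-hol}
\begin{enumerate}[(a)]
\item For each $L$ there is $k$ such that, if $n\ge k$ and $\cH$ is a $cs$-holonomy of size at most $L$ defined on $Z=f^{-n}B^u(f^nx,2)$, then $\diam f^{n-k}(\cH Z)<1$.
\item For each $\eps>0$, a $cs$-holonomy defined on $B^u(x,2)$ whose path $\gamma_x$ is short enough increases unstable distances in this ball by at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-center}(a), the holonomies $f^j\cH f^{-j}$, $j\ge0$, have size at most some $L'=L'(L)$. By compactness there is $\delta>0$ such that holonomies of size at most $L'$ send balls of radius $\delta$ in their domain to sets of diameter less than $1$. Take $2\sigma^k\le\delta$. Item (b) holds because local unstable leaves vary continuously in the $C^1$ topology.
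\end{proof}

\subsection{Transitivity of the center flow}
From here until Section~\ref{s-flows}, $f$ is a $C^1$ flow-type diffeomorphism and $\Phi$ is transitive. The next lemma is known; see \cite{GM}.

\begin{lemma}\label{lem-trans}
There is $L$ such that:
\begin{enumerate}[(a)]
\item any point is joined to any unstable ball of radius $1/2$ by a $cs$-path of size at most $L$;
\item every center arc of length $L$ meets every nonempty closed $\Fu$-saturated set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a nonempty closed $\Fcu$-saturated set. Take $x$ close to $K$ with dense forward $\Phi$-orbit. Its fundamental arc lies in local stable leaves of points of $K$, and the iterates of this arc cover the forward orbit. So this orbit accumulates only on $K$, and $K=M$. Thus $\Fcu$ is minimal, and symmetrically so is $\Fcs$. Item (a) follows by transversality and compactness.

Now let $K$ be nonempty, closed and $\Fu$-saturated. By (a), join $f^{-n}x$ to $f^{-n}K$ by a $cs$-path of bounded size, and apply $f^n$. The stable arcs shrink and the center arcs stay bounded. In the limit we get a center path of uniformly bounded length from $x$ to $K$.
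\end{proof}

\section{Main results}\label{s-results}

We begin with the Margulis measures. Put $h=\htop(f)$.

\begin{theorem}\label{thm-marg}
Every unstable leaf carries a Radon measure $m=m^u$ such that:
\begin{enumerate}[\rm(M1)]
\item $m(fZ)=e^hm(Z)$;
\item for each $r>0$, $m(B^u(x,r))$ lies between two positive constants independent of $x$;
\item $cs$-holonomies of size at most $L$ change $m$ by a factor bounded in terms of $L$;
\item if $Z$ is a Borel subset of the domain of a $cs$-holonomy $\cH$ and the length of $f^n\gamma_z$ tends to $0$ for each $z\in Z$, then $m(\cH Z)=m(Z)$;
\item in a box, $y\mapsto m(Z\cap P_y)$ is Borel for each Borel set $Z$.
\end{enumerate}
\end{theorem}

Applying this to $f^{-1}$ gives measures $m^s$ on the stable leaves. A finite measure on $M$ is \emph{$u$-regular} if its conditional measures on the $u$-plaques of every box are absolutely continuous with respect to $m$. This class is preserved by $f$, by mixtures, and by passing to absolutely continuous measures. We define \emph{$s$-regular} measures symmetrically. Let $\cG$ be the set of invariant $u$-regular probability measures.

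\begin{theorem}\label{thm-reg}
\begin{enumerate}[(a)]
\item Each $\mu\in\cG$ has entropy $h$, and its conditionals on $u$-plaques are the normalized restrictions of $m$. In particular $\supp\mu$ is $\Fu$-saturated.
\item The set $\cG$ is compact, and every nonempty closed invariant $\Fu$-saturated set carries one of its elements.
\item An invariant probability measure with entropy $h$ and with $\lambda^c\le0$ almost everywhere belongs to $\cG$.
\end{enumerate}
\end{theorem}

Call $f$ \emph{degenerate} if $\Phi$ is a suspension and, in addition, some nonempty closed proper subset of $M$ is saturated by both $\Fs$ and $\Fu$. Accessible diffeomorphisms are not degenerate.

\begin{theorem}\label{thm-class}
Let $f$ be a nondegenerate $C^1$ flow-type diffeomorphism with transitive center flow. Exactly one of the following holds.
\begin{enumerate}
\item The map $f$ is the time-one map of a continuous time change of $\Phi$. Both strong foliations are minimal, all invariant measures have zero center exponent, and there is a unique MME, which is Bernoulli.
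\item The foliations $\Fu$ and $\Fs$ have the same finite number $r$ of minimal sets, and $f$ permutes each of the two families with the same number $k$ of cycles. There are exactly $2k$ MMEs. Each cycle for $\Fu$ is the support of one with $\lambda^c<0$, and each cycle for $\Fs$ is the support of one with $\lambda^c>0$. For a cycle of length $p$, the normalized restriction of the MME to each of its minimal sets is Bernoulli and exponentially mixing for $f^p$.
\end{enumerate}
\end{theorem}

So, among these maps, the dichotomy of Theorem~\ref{thm-main} holds if and only if $\Fu$ has a unique minimal set.

\begin{addendum}\label{add}
In case (2), $k=1$ if $f$ is topologically transitive, and $r=1$ if $f$ is topologically mixing or if $\Phi$ is not a suspension.
\end{addendum}

If one strong foliation is minimal, then $f$ is topologically mixing and nondegenerate, and $\Phi$ is transitive. Hence the dichotomy holds under this assumption alone.

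\section{Building Margulis systems of measures}

We prove Theorem~\ref{thm-marg}. Let $a_n(x)$ be the least number of sets $Z$ with $\diam f^nZ<1$ that cover the closed ball $\bar B^u(x,1)$, and let $a_n=\sup_xa_n(x)$.

\begin{lemma}\label{lem-growth}
We have $C^{-1}e^{nh}\le a_n(x)\le Ce^{nh}$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
Clearly $a_{n+j}\le a_na_j$. So $h'=\lim\frac1n\log a_n$ exists and $a_n\ge e^{nh'}$.

By Lemma~\ref{lem-trans}(a), there is $\delta>0$ such that for all $x,y$ some $cs$-holonomy of bounded size maps $B^u(x,2\delta)$ into $B^u(y,1)$. Apply Lemma~\ref{lem-hol}(a) to its inverse. For large $n$, we find that $B^u(x,\delta)$ is covered by $a_n(y)$ sets $Z$ with $\diam f^{n-k}Z<1$. A unit ball is covered by boundedly many $\delta$-balls, so $a_n\le a_ka_{n-k}\le Ca_n(y)$.

Let $E$ be a maximal $4$-separated subset of $f^n\bar B^u(x,1)$, so that $a_n(x)\le C\#E$. The closed unit balls centered on $E$ lie in $f^n\bar B^u(x,2)$, and a set of diameter less than $1$ meets at most one of them. Hence $\#E\cdot\inf_ya_j(y)\le Ca_{n+j}$, and therefore $a_na_j\le Ca_{n+j}$. This supermultiplicativity gives $a_n\le Ce^{nh'}$.

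It remains to see that $h'=h$. Points of a local unstable leaf whose $n$-th iterates are $1$-separated for $d_u$ are $(n,\eps)$-separated, for a fixed small $\eps$. So $h'\le h$.

Conversely, fix $\eps>0$ and $o\in M$. Each $y$ near $o$ is at stable distance less than $\eps$ from a point $\cH(z)$, where $z\in B^u(o,1)$ and $\cH$ slides $B^u(o,2)$ along center arcs of length at most $1$. Cover $\bar B^u(o,1)$ by $a_{n+j}(o)$ sets $Z$ with $\diam f^{n+j}Z<1$, and mark a point in each. Let $z'$ be the marked point of a set containing $z$. If $j$ is large in terms of $\eps$, then $\cH(z')$ stays $\eps$-close to $\cH(z)$ up to time $n$, by Lemma~\ref{lem-hol}(a). So a neighborhood of $o$ is $(n,2\eps)$-spanned by $O(e^{nh'})$ center arcs of length $2$. By Lemma~\ref{lem-center}(a), each of them is $(n,\eps)$-spanned by $O(n)$ points. Hence $h\le h'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-marg}]
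For a subset $Z$ of an unstable leaf and $r>0$, set
$$m_r(Z)=\lim_{N\to\infty}\inf\Big\{\sum_ie^{-n_ih}:\ Z\subset\bigcup_iZ_i,\ n_i\ge N,\ \diam f^{n_i}Z_i<r\Big\},$$
where the covers are at most countable. This is a metric outer measure, hence a Borel measure on the leaf. It is nonincreasing in $r$. We define
$$m=\int_1^2m_r\,dr,\qquad\text{so that}\quad m_2\le m\le m_1 .$$
Shifting the $n_i$ by one gives (M1).

Lemma~\ref{lem-growth} bounds $m_r(\bar B^u(x,1))$ from above, uniformly in $x$, for each $r>0$. For a lower bound, take a cover of $\bar B^u(x,1)$ admissible for $m_2$. The $Z_i$ can be enlarged to open sets, so we may assume the cover is finite. For large $n$,
$$C^{-1}e^{nh}\le a_n(x)\le C\sum_ia_{n-n_i}\le C'e^{nh}\sum_ie^{-n_ih}.$$
This bounds $m_2(\bar B^u(x,1))$ from below. Any ball of radius $r$ contains the preimage of a closed unit ball under a fixed iterate and is covered by boundedly many unit balls. So (M2) holds.

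Let $Z$ be a compact subset of the domain of $\cH$. For large $N$, Lemma~\ref{lem-hol}(a) turns an admissible cover $(Z_i,n_i)$ for $m_2(Z)$ into an admissible cover $(\cH(Z_i\cap Z),n_i-k)$ for $m_1(\cH Z)$. Hence $m(\cH Z)\le e^{kh}m(Z)$. Regularity and symmetry give (M3).

For (M4), by Egorov's theorem and (M3) we may assume that $Z$ is compact and that the lengths of $f^n\gamma_z$ tend to $0$ uniformly on $Z$. Lemma~\ref{lem-hol}(b), applied to $f^{n_i}\cH f^{-n_i}$, gives $m_r(\cH Z)\le m_{r-\eps}(Z)$ for $1\le r\le 2$ and $0<\eps<1/2$. Integrating in $r$,
$$m(\cH Z)\le\int_{1-\eps}^{2-\eps}m_r(Z)\,dr\le m(Z)+\eps\,m_{1/2}(Z).$$
Let $\eps\to0$, and exchange the roles of $Z$ and $\cH Z$.

Finally let $Z$ be a compact subset of a box. For fixed $N$, the infimum defining $m_r(Z\cap P_y)$ can be taken over finite open covers, so it is upper semicontinuous in $(r,y)$. This gives (M5) for compact sets, and Dynkin's theorem gives it for Borel sets.
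\end{proof}

The rest of the paper uses $m$ only through (M1)--(M5). So we may keep the same measures when we replace $f$ by an iterate.

\section{Regular measures}\label{s-reg}

\subsection{Invariant regular measures}
A $u$-regular measure is a mixture of measures $\rho m$, each carried by one leaf, with $0\le\rho\in L^1(m)$. We will twice use the following consequence of dominated convergence. Let $D_n\ge0$ be convex, positively homogeneous functionals on finite measures, uniformly Lipschitz for the total variation norm $\|\cdot\|$.
\begin{itemize}
\item[$(*)$] If $D_n(\rho m)\to0$ for a dense set of nonnegative $\rho\in L^1(m)$ on each leaf of a closed $\Fu$-saturated set $X$, then $D_n(\nu)\to0$ for every $u$-regular $\nu$ carried by $X$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm-reg}(a),(b)]
Given a measure $\nu$ on a box $V$, let $\Pi\nu$ have the same projection to $T$, and have the normalized restrictions of $m$ as conditionals. Put $D_n(\nu)=\|(I-\Pi)((f^n_*\nu)|_V)\|$. If $\rho$ is continuous with compact support in a leaf, then $f^n_*(\rho m)=e^{-nh}(\rho\circ f^{-n})m$. The oscillation of $\rho\circ f^{-n}$ on plaques tends to $0$ uniformly. By (M1) and (M2), only $O(e^{nh})$ plaques meet its support. So $D_n(\rho m)\to0$. By $(*)$, each $\mu\in\cG$ satisfies $\mu|_V=\Pi(\mu|_V)$, which identifies its conditionals.

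Fix a finite cover of $M$ by boxes with $u$-plaques of diameter at most $1$. Let $\cK_C$ be the set of measures $\nu$ such that, in each of these boxes, $\nu|_V\le\kappa\otimes m|_P$ for some measure $\kappa$ on $T$ of mass at most $C$. This set is convex and weakly compact, and by (M3) it consists of $u$-regular measures. For $C$ large it contains $\cG$, which is therefore compact.

For $C$ large it also contains every $f^j_*(m|_{B^u(x,1)})$, $j\ge0$. Indeed, the plaques meeting $f^jB^u(x,1)$ lie in $f^jB^u(x,2)$, so there are $O(e^{jh})$ of them. Consequently, if $Z_n\subset B^u(x_n,1)$ and $\inf_nm(Z_n)>0$, then
\begin{equation}\label{eq-limits}
\text{every limit point of }\ \frac1{n\,m(Z_n)}\sum_{j<n}f^j_*(m|_{Z_n})\ \text{ belongs to }\cG.
\end{equation}
This proves (b).

For small $\eps$, the Bowen ball $\{y:d(f^jx,f^jy)<\eps,\ 0\le j\le n\}$ lies in one of the boxes and projects along $cs$-plaques into $f^{-n}B^u(f^nx,1)$. So any $\mu\in\cG$ gives it mass at most $Ce^{-nh}$. Thus $\mu$ has entropy at least $h$.
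\end{proof}

\subsection{Identification of the conditionals}\label{s-ident}
Let $\mu$ be an invariant probability measure. There are finite partitions $\cP$ of arbitrarily small diameter such that the $\sigma^n$-neighborhoods of $\partial\cP$ have summable $\mu$-measures \cite{LS}. Call them \emph{admissible}; they are stable under finite joins. Partially hyperbolic $C^1$ diffeomorphisms with one-dimensional center are entropy-expansive \cite{DFPV}, so $h(f,\mu)=h(f,\mu,\cP)$ once the diameter is small \cite[Theorem 3.5]{Bo}.

Fix such a $\cP$, and place the closure of each of its elements in a box. Let $t(x)$ be the transverse coordinate of $x$ in the box of $\cP(x)$, with values in the disjoint union of the discs $T$. Let $\cP^u$ be the partition into fibers of $t$, and put
$$\eta=\bigvee_{j\ge0}f^j\cP,\qquad \xi=\eta\vee\cP^u .$$
As $\cP$ has small diameter, $f^{-1}\xi=\xi\vee f^{-1}\cP$. By the Borel--Cantelli lemma, $\xi(x)$ contains an unstable ball around $x$ for almost every $x$. Moreover $\eta(x)\subset\Fcu_\loc(x)$. Indeed, if $y\in\eta(x)$, the stable arc from $y$ to $\Fcu_\loc(x)$ stays short under all backward iterates, so it is trivial.

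\begin{lemma}\label{lem-LY}
If $\lambda^c\le0$ almost everywhere, then $h(f,\mu)\le H(f^{-1}\xi\mid\xi)$.
\end{lemma}

\begin{proof}
Let $\cT$ be the pull-back by $t$ of a finite partition whose boundary is null for $t_*\mu$. Fix $\eps>0$. Let $\cQ_n$ be a partition of $M$ into $O(e^{3\eps n\dim M})$ sets of diameter at most $e^{-3\eps n}$. Then
\begin{align*}
nh(f,\mu)&=H\Big(\bigvee_{j=1}^nf^{-j}\cP\,\Big|\,\eta\Big)
\le H(\cQ_n)+\sum_{j<n}H(f^{-j-1}\cP\mid f^{-j}\eta\vee\cQ_n)\\
&\le H(\cQ_n)+nH(f^{-1}\cP\mid\eta\vee\cT)+\sum_{j<n}H(f^{-j}\cT\mid f^{-j}\eta\vee\cQ_n).
\end{align*}
We claim that the terms of the last sum tend to $0$ as $n\to\infty$, uniformly in $j$.

Put $g=\log\|Df|E^c\|+\eps$. The set $G_n$ of points with $S_jg\le2\eps n$ for all $j\le n$ has measure tending to $1$. Let $x\in G_n$ and $y\in(f^{-j}\eta\vee\cQ_n)(x)$. Since $y\in\Fcu_\loc(x)$, the point $z=\Fu_\loc(y)\cap\Fc_\loc(x)$ exists, and it lies within $Ce^{-3\eps n}$ of $x$. By Lemma~\ref{lem-center}(b), $d(f^iz,f^ix)\le Ce^{-\eps n}$ for $i\le n$. The points $f^ix$ and $f^iy$ are close for $i\le j$, so by induction $f^jz\in\Fu_\loc(f^jy)$. Hence $t(f^jy)$ and $t(f^jx)$ are $o(1)$-close. It follows that, outside a set of points $x$ of measure $o(1)$, the atom $(f^{-j}\eta\vee\cQ_n)(x)$ lies in one atom of $f^{-j}\cT$. The conditional entropy is thus at most $o(1)\log\#\cT$, as claimed.

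Dividing by $n$ gives $h(f,\mu)\le3\eps\dim M+H(f^{-1}\cP\mid\eta\vee\cT)$. Let $\eps\to0$, and let $\cT$ increase to $\cP^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-reg}(c)]
Let $m_{\xi(x)}$ be the normalized restriction of $m$ to $\xi(x)$. The function $w(x)=\log m(\xi(x))$ is finite almost everywhere, and measurable by (M5). By (M1),
$$0\le-\log m_{\xi(x)}\big((f^{-n}\xi)(x)\big)=nh+w(x)-w(f^nx).$$
A measurable coboundary that is bounded below has zero integral \cite{LS}. So Lemma~\ref{lem-LY} and Jensen's inequality give
$$nh\le H(f^{-n}\xi\mid\xi)\le-\int\log m_{\xi(x)}\big((f^{-n}\xi)(x)\big)\,d\mu=nh .$$
By the equality case, the conditional measure $\mu_{\xi(x)}$ agrees with $m_{\xi(x)}$ on the finitely many atoms of $f^{-n}\xi$ in $\xi(x)$. Their diameters tend to $0$, so $\mu_{\xi(x)}=m_{\xi(x)}$ and $\mu$ is $u$-regular.
\end{proof}

\subsection{Coupling and the Bernoulli property}

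\begin{proposition}\label{prop-couple}
Let $\Lambda$ be an $f$-invariant minimal set of $\Fu$. Let $V=T\times P$ be a box meeting $\Lambda$, and let $K\subset P$ be a Borel set with $m(K)>0$. Any two $u$-regular probability measures on $\Lambda$ have a coupling under which almost every pair $(x,x')$ has a forward iterate lying in a single plaque $T\times\{z\}$ with $z\in K$.
\end{proposition}

\begin{proof}
By minimality and compactness, there is $R$ such that every unstable ball of radius $R$ in $\Lambda$ contains a $u$-plaque of $V$. Let $U$ be a bounded open subset of a leaf of $\Lambda$, and take a compact $U'\subset U$ with $m(U')\ge m(U)/2$. By (M1) and (M2), a maximal $2R$-separated subset of $f^nU'$ has at least $C^{-1}e^{nh}m(U)$ points. The $R$-balls around them are disjoint, and they lie in $f^nU$ for large $n$. By (M3), there is $c_0>0$, independent of $U$, such that
$$D_n(\nu):=\Big\|\big(c_0\|\nu\|\,m|_P-\pi_*((f^n_*\nu)|_V)\big)^+\Big\|$$
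vanishes for $\nu=m|_U$ and $n$ large. Positive combinations of the indicators $1_U$ are dense, so $(*)$ gives $D_n(\nu)\to0$ for all $u$-regular $\nu$ on $\Lambda$.

Let $\nu,\nu'$ be two such measures with equal mass. For large $n$, the projections by $\pi$ of $(f^n_*\nu)|_V$ and $(f^n_*\nu')|_V$ have a common part on $K$ of mass at least $\frac12c_0m(K)\|\nu\|$. Lift this part to submeasures of $f^n_*\nu$ and $f^n_*\nu'$, couple these independently over $\pi$, and pull back by $f^n$. This couples a fixed proportion of $\nu$ and $\nu'$ in the required way. The remainders are $u$-regular with equal mass, so we repeat the construction and add up the partial couplings.
\end{proof}

\begin{corollary}\label{cor-bern}
Let $\Lambda$ be as above. Assume that for each $\eps>0$ one can choose $V$ and $K$ so that $\limsup_nd(f^nx,f^nx')\le\eps$ whenever $x,x'\in T\times\{z\}$ with $z\in K$. Then $\Lambda$ carries a unique $\mu\in\cG$. It is Bernoulli, and $f^n_*\nu\to\mu$ for every $u$-regular probability measure $\nu$ on $\Lambda$.
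\end{corollary}

\begin{proof}
Take $\mu\in\cG$ on $\Lambda$. Coupling $\nu$ with $\mu$ and letting $\eps\to0$ gives $f^n_*\nu\to\mu$. Uniqueness follows.

Let $\cP$ and $\xi$ be as in Section~\ref{s-ident}. Almost every $\mu_{\xi(x)}$ is $u$-regular, so we can couple it with $\mu$. For a coupled pair $(y,y')$ and large $j$, the atoms $\cP(f^jy)$ and $\cP(f^jy')$ can differ only if $f^jy'$ is $2\eps$-close to $\partial\cP$. This event has probability independent of $j$, which tends to $0$ with $\eps$. So the $\bar d$-distance between the laws of $(\cP(f^jy))_{1\le j\le n}$ under $\mu_{\xi(x)}$ and under $\mu$ tends to $0$ as $n\to\infty$, for almost every $x$ and hence in the mean.

By convexity of $\bar d$, this mean can only decrease if $\xi$ is replaced by one of the coarser partitions $\bigvee_{j=0}^\ell f^j\cP$. Thus $\cP$ is very weak Bernoulli. A system with an increasing generating sequence of very weak Bernoulli partitions is Bernoulli \cite{O,OW}, and the admissible partitions provide such a sequence.
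\end{proof}

\section{The nonhyperbolic case}\label{s-rigid}

\begin{proposition}\label{prop-rigid}
If $f$ is nondegenerate and some invariant probability measure $\mu$ is both $u$-regular and $s$-regular, then case (1) of Theorem~\ref{thm-class} holds.
\end{proposition}

We need charts that contain whole center leaves. Let $S$ and $U$ be small stable and unstable balls around a point $o$. The \emph{long box} at $o$ is the local homeomorphism
$$\Theta:S\times U\times\RR\to M,\qquad\Theta(a,b,t)=\Phi^t\big(\Fu_\loc(a)\cap\Fcs_\loc(b)\big).$$
The map $f$ lifts to $F(a,b,t)=(a,b,t+\tau(\Theta(a,b,t)))$. The leaves of $\Theta^*\Fu$ are graphs over the sets $\{a\}\times U$, and those of $\Theta^*\Fs$ are graphs over the sets $S\times\{b\}$. By continuity this holds for the leaves through a fundamental domain of $F$, if $S$ and $U$ are small enough. It then holds for all leaves by $F$-invariance. Sliding along these graphs defines $u$- and $s$-holonomies between the lines $\{(a,b)\}\times\RR$. They are increasing, commute with $F$, and depend continuously on the parameters.

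The pull-back $\Theta^*\mu$ is an $F$-invariant Radon measure. We write it as $\int\theta_{a,b}\,d\omega(a,b)$, where $\theta_{a,b}$ is an $F$-invariant measure on the line giving mass $1$ to half-open fundamental intervals. By Lemma~\ref{lem-trans}(b) applied to $\supp\mu$, we have $\omega\ne0$. For $x=\Theta(a,b,t)$, let $\theta_x$ be the translate of $\theta_{a,b}$ by $-t$. By uniqueness of disintegrations, $\theta_x$ is independent of the long box for $\mu$-almost every $x$.

\begin{proof}[Proof of Proposition~\ref{prop-rigid}]
We proceed in four steps.

\step{1}{The measures $\theta$ are almost everywhere invariant under both holonomies.}
Label each unstable graph by the point $(a,o,t)$ where it crosses $b=o$, and use $(a,b,t)$ as new coordinates. Then $u$-holonomies preserve $t$. By Theorem~\ref{thm-reg}(a) and (M3), on the fundamental domain $X_0=\{0\le t<\tau(a)\}$ we have
$$\Theta^*\mu=J(a,b,t)\,\kappa_1(da)\,\kappa_a(dt)\,m^u(db),$$
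with $J>0$ and $\kappa_a$ probability measures. So $\omega$ is equivalent to $\kappa_1\otimes m^u$, and $\theta_{a,b}=j(a,b,\cdot)\kappa_a$ for a measurable function $j$.

For nearby points $x,y$ of an unstable leaf, let $\Delta(x,y)$ be the total variation distance, on a fundamental interval, between $\theta_y$ and the image of $\theta_x$ by $u$-holonomy. In a long box it equals $\|j(a,b,\cdot)-j(a,b',\cdot)\|_{L^1(\kappa_a)}$. This expression does not involve $t$, so $\Delta(f^{-n}x,f^{-n}y)=\Delta(x,y)$.

Fix $\eps>0$. There are $\delta>0$ and a set $G$ with $\mu(G)>1-\eps$ such that $\Delta(x,y)<\eps$ whenever $x,y\in G$ and $d_u(x,y)<\delta$. To see this, cover $M$ by the images of bounded open parts of finitely many long boxes. In each, approximate $j$ in $L^1(\omega(da,db)\kappa_a(dt))$ by a uniformly continuous function, and discard the set of $(a,b)$ where the error in $L^1(\kappa_a)$ is at least $\eps/3$. By Markov's inequality this set can be made as small as we wish.

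Let $\varpi$ be the self-joining of $(\Theta^*\mu)|_{X_0}$ that is independent over the unstable graphs. Both of its marginals project to measures bounded by $C\mu$. For large $n$, the map $f^{-n}$ brings all these pairs within unstable distance $\delta$, so $\varpi\{\Delta\ge\eps\}\le2C\eps$. Hence $\Delta=0$ almost everywhere for $\varpi$. This means that, off an $\omega$-null set, $j(a,b,\cdot)$ does not depend on $b$.

The same argument for $f^{-1}$ gives almost everywhere $s$-invariance, and shows that $\omega$ is equivalent to $m^s\otimes\kappa_2$ for some $\kappa_2$. Therefore $\omega$ is equivalent to $m^s\otimes m^u$, and has full support.

\step{2}{They have a continuous version, invariant everywhere.}
Choose $(a_0,b_0)$ typical for $m^s\otimes m^u$. Transport $\theta_{a_0,b_0}$ by $s$-holonomy to $(a,b_0)$, and then by $u$-holonomy to $(a,b)$. This family is weakly continuous and $u$-invariant, and by Fubini's theorem it equals $\theta_{a,b}$ almost everywhere. Transporting in the other order gives a continuous $s$-invariant version. Since $\omega$ has full support, the two versions coincide, and so do those obtained from overlapping long boxes. From now on $\theta_x$ denotes this version, defined for all $x\in M$.

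\step{3}{The measures $\theta_x$ have no atoms and have full support.}
Suppose that some $\theta_x$ has an atom or a gap in its support. By Step~2 and connectedness, they all do. One of the sets $\{x:\theta_x(\{0\})\ge c\}$, $c>0$, or $\{x:0\in\supp\theta_x\}$ is then nonempty and proper. These sets are saturated by $\Fs$ and $\Fu$ and are closed along center leaves, hence closed. We will show that $\Phi$ is a suspension, which contradicts nondegeneracy.

In a long box, let $t_0$ be an atom of $\theta_o$ or an endpoint of a gap. The holonomy around the loop $(o,o),(a,o),(a,b),(o,b),(o,o)$ preserves $\theta_o$, so it sends $t_0$ into a fixed countable set. It depends continuously on $(a,b)$ and is trivial for $a=o$. Hence it fixes $t_0$. So through $(o,o,t_0)$ passes a continuous graph $t=t_0(a,b)$ that is a union of stable graphs and also a union of unstable graphs.

Let $Y(a,b,t)$ be the signed $\theta_{a,b}$-measure of the interval $(t_0(a,b),t]$. This function is constant on stable and unstable graphs, and its increments along center lines are given by $\theta$. Locally on $M$, these properties determine it up to a constant. We therefore get a function $Y$ on the universal cover of $M$ which deck transformations change by additive constants.

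Put $\bar Y=\int_0^{\max\tau}Y\circ\Phi^t\,dt$. In a long box, $Y$ is a monotone function of a continuous coordinate that increases strictly along center lines. So $\bar Y$ is continuous by dominated convergence. Since fundamental intervals have mass $1$, we have $\bar Y\circ\Phi^s-\bar Y\ge s$ for $s\ge0$. As in \cite{Ti}, add to $\bar Y$ a primitive of a smooth closed $1$-form of norm less than $1/2$, chosen to make all periods rational. An integer multiple of the sum defines a continuous map $M\to\RR/\ZZ$ that increases along orbits at rate at least $1/2$. So $\Phi$ is a suspension.

\step{4}{Conclusion.}
Define $\psi^s(x)=\Phi^t(x)$, where $t$ is determined by $\int_0^td\theta_x=s$. By Steps 2 and 3, this is a continuous time change of $\Phi$ that permutes the leaves of $\Fs$ and of $\Fu$, and $\psi^1=f$. The map $f$ preserves the $\psi$-time of center arcs. Hence short center arcs stay short under all iterates, and no nontrivial center arc shrinks to a point. By Lemma~\ref{lem-center}(b) for $f$ and $f^{-1}$, every invariant measure has zero center exponent.

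Minimality follows from an argument of Plante \cite{Pl}. Let $\Lambda$ be a minimal set of $\Fu$. The sets $\psi^s\Lambda$ are pairwise equal or disjoint. By Lemma~\ref{lem-trans}(b) they cover $M$ as $s$ ranges over a bounded interval. So the stabilizer of $\Lambda$ is a nontrivial closed subgroup of $\RR$. Suppose it is $c\ZZ$. Then $p(\psi^s\Lambda)=s$ defines a continuous map $p:M\to\RR/c\ZZ$, and $\Phi$ is a suspension. As $p\circ f=p+1$, the map $p$ is constant on stable leaves. So $\Lambda$ is also $\Fs$-saturated and $f$ is degenerate, a contradiction. Hence the stabilizer is $\RR$ and $\Lambda=M$. The same holds for $\Fs$.

Since short center arcs stay short, Corollary~\ref{cor-bern} applies with $\Lambda=M$, $V$ a small box and $K=P$. So $\cG$ consists of a single Bernoulli measure. By Theorem~\ref{thm-reg} it is the unique MME.
\end{proof}

\section{The hyperbolic case}\label{s-hyp}

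We now assume that no invariant probability measure is both $u$-regular and $s$-regular, and we prove case (2) of Theorem~\ref{thm-class}. The assumption passes to $f^{-1}$ and, by averaging, to the iterates of $f$.

\subsection{Uniform contraction on average}
Every $\mu\in\cG$ has $\lambda^c<0$ almost everywhere. Otherwise its normalized restriction to $\{\lambda^c\ge0\}$ would lie in $\cG$ and have entropy $h$, so it would be $s$-regular by Theorem~\ref{thm-reg}(c) for $f^{-1}$. As $\cG$ is compact, we can fix $c>0$ with $e^{-c}\ge\sigma$ and a Lipschitz function $g$ such that
$$g>\log\|Df|E^c\|+c\qquad\text{and}\qquad\int g\,d\mu<-c\quad\text{for all }\mu\in\cG.$$

\begin{lemma}\label{lem-LD}
There are $\alpha,\gamma>0$ such that $\int_{B^u(x,1)}e^{\alpha S_ng}\,dm\le Ce^{-\gamma n}$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
Let $I_n(\alpha)$ be the supremum of this integral over $x$, for $0<\alpha\le1$. Cover $f^nB^u(x,1)$ by the unit balls centered on a maximal $1$-separated subset. The function $S_ng\circ f^{-n}$ has bounded oscillation on each of them. The balls of half the radius are disjoint, lie in $f^nB^u(x,2)$, and have measure bounded below. With (M1), this gives $I_{n+j}\le C_1I_nI_j$, where $C_1$ does not depend on $\alpha$.

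By \eqref{eq-limits} and the choice of $g$, the measure of $\{z\in B^u(x,1):S_ng(z)>-cn\}$ tends to $0$ uniformly in $x$. So $\limsup_nI_n(A/n)\le Ce^{-Ac}$ for each $A>0$, with $C$ independent of $A$. Choose $A$ and then $n\ge A$ so that $C_1I_n(A/n)\le1/2$, and take $\alpha=A/n$.
\end{proof}

Call $z$ \emph{$L$-good} if $S_ng(z)\le L$ for all $n\ge0$. By Lemma~\ref{lem-LD}, the points of $B^u(x,1)$ that are not $L$-good have measure at most $Ce^{-\alpha L}$. By Lemma~\ref{lem-center}(b), if a path starts at an $L$-good point and consists of a center arc followed by a stable arc, both of length at most $d\le\delta e^{-L}$, then
\begin{equation}\label{eq-good}
\text{its $n$-th iterate has length at most }2de^{L-cn}.
\end{equation}

\subsection{Counting the MMEs}
Fix $L$ so large that the $L$-good points have positive measure in every unit unstable ball. By \eqref{eq-good}, there is $\delta_1>0$ such that any two $\Fu$-saturated sets $A,B$ with $d(A,B)<\delta_1$ satisfy $d(f^nA,f^nB)\le Ce^{-cn}$.

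Cover $M$ by $N$ sets of diameter less than $\delta_1$, and suppose that $\Fu$ has distinct minimal sets $\Lambda_0,\dots,\Lambda_N$. For each $n$, two of the sets $f^{-n}\Lambda_i$ are $\delta_1$-close. So $\min_{i\ne j}d(\Lambda_i,\Lambda_j)\le Ce^{-cn}$ for all $n$, which is impossible for disjoint compact sets. Thus there are finitely many minimal sets, and $f$ permutes them.

Let $\Lambda$ be one of them, with period $p$. Take a set of positive measure of $L$-good points in a leaf of $\Lambda$, and a small box $V=T\times P$ such that its intersection $K$ with $P$ still has positive measure. By \eqref{eq-good}, points of a $cs$-plaque over $K$ are forward asymptotic. So Corollary~\ref{cor-bern} applies to $f^p$ and gives a Bernoulli measure $\mu_\Lambda$ with support $\Lambda$. Its average $\bar\mu_\Lambda$ along the cycle is an ergodic element of $\cG$, hence an MME with $\lambda^c<0$.

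Conversely, let $\mu$ be an MME with $\lambda^c\le0$. It lies in $\cG$, so its support contains some minimal set $\Lambda$. Since $\bar\mu_\Lambda$ has conditionals $m$, we can choose $K$ as above consisting of forward generic points for $\bar\mu_\Lambda$. We have $\mu(V)>0$, so $\mu(\pi^{-1}K)>0$ by Theorem~\ref{thm-reg}(a) and (M3). The points of $\pi^{-1}K$ are also generic for $\bar\mu_\Lambda$, so $\mu=\bar\mu_\Lambda$.

Hence the MMEs with $\lambda^c\le0$ correspond bijectively to the cycles for $\Fu$, and they all have $\lambda^c<0$. The symmetric statement holds for $\Fs$.

To compare the two counts we use the twin measures of \cite[Proposition 3.9]{BFT}, which holds for $C^1$ diffeomorphisms. Let $\mu$ be ergodic with $\lambda^c<0$, and let $W^c(x)$ be the set of points of $\Fc(x)$ exponentially attracted by the orbit of $x$. Suppose that, for almost every $x$, the leaf $\Fc(x)$ is noncompact and without fixed points, and $W^c(x)$ is bounded in it. That proposition and its proof show that $W^c(x)$ is an open arc, and that $\beta(x)=\sup W^c(x)$ maps $\mu$ isomorphically onto a measure with $\lambda^c\ge0$.

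These hypotheses hold for an MME. Compact center leaves are normally hyperbolic, so there are countably many, and they carry no entropy while $h>0$. A leaf containing a fixed point is compact. Finally, let $x$ be recurrent and suppose that some $y\in W^c(x)$ is separated from $x$ by a fundamental arc. The iterates of the arc from $x$ to $y$ have length bounded above and below, so along a recurrence they converge to a closed center loop through $x$.

The map $\mu\mapsto\beta_*\mu$ is injective. Indeed, if $\beta_*\mu_1=\beta_*\mu_2$, then $\beta(x_1)=\beta(x_2)$ for some generic points $x_i$ of $\mu_i$. The arcs $W^c(x_i)$ then overlap, so $\mu_1=\mu_2$. Using $f^{-1}$ as well, we conclude that the two numbers of cycles are equal. Applying this to an iterate that fixes all minimal sets shows that the numbers of minimal sets are equal.

\begin{proof}[Proof of Addendum~\ref{add}]
Suppose $k\ge2$, and let $A$ and $B$ be the unions of two distinct cycles for $\Fu$. Let $X_A$ be the set of points whose forward $\Phi$-orbit meets $A$ before $B$, and define $X_B$ likewise. These sets are disjoint and $f$-invariant. For $0<\delta<d(A,B)$, the compact set $\Phi^{[-\delta,0]}A$ lies in $X_A$. By Lemma~\ref{lem-trans}(b), finitely many of its translates cover $M$, so it has interior. The same holds for $X_B$, so $f$ is not transitive. If $f$ is mixing, apply this to an iterate fixing all minimal sets to get $r=1$.

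The last assertion is a theorem of Guelman and Martinchich \cite[Theorem A and Section 3]{GM}: if the center flow is transitive and not a suspension, then $\Fu$ has a unique minimal set.
\end{proof}

\subsection{Exponential mixing}
Replacing $f$ by $f^p$, we assume $f\Lambda=\Lambda$ and write $\mu=\mu_\Lambda$. All leaves in this subsection lie in $\Lambda$. For a function $\rho$ on an unstable leaf and $\sigma\le b<1$, put
$$\|\rho\|_b=\sup|\rho|+\sup\big\{b^{-k}|\rho(y)-\rho(z)|:k\ge0,\ d_u(f^ky,f^kz)\le1\big\}.$$
This norm is submultiplicative and does not increase under composition with $f^{-1}$. By Lemma~\ref{lem-hol}(a), it changes by a bounded factor under a $cs$-holonomy of bounded size, provided the holonomy and its inverse are defined on the $2$-neighborhoods of the supports.

Fix $0<\vartheta<1$ and $b=\sigma^\vartheta$. Then $\|\cdot\|_b$ is dominated by the $\vartheta$-H\"older norm. A \emph{test function} is a function $\rho$ supported in a closed unit unstable ball with $\|\rho\|_b\le1$. For a continuous function $v$ on $\Lambda$ define
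$$A_n=A_n(v)=\sup_\rho\Big|\int\rho\cdot v\circ f^n\,dm\Big|,\qquad B_n=e^{-\gamma'n}+\sum_{k=0}^ne^{-\gamma'k}A_{n-k},$$
where $\rho$ ranges over test functions and $\gamma'=\min(\gamma,c\vartheta)$. Let $N(Z)$ be the number of unit unstable balls needed to cover $Z$. By (M1) and a Lipschitz partition of unity, any compactly supported $\rho$ satisfies
\begin{equation}\label{eq-dec}
\Big|\int\rho\cdot v\circ f^n\,dm\Big|\le Ce^{-kh}N(f^k\supp\rho)\,\|\rho\circ f^{-k}\|_b\,A_{n-k}\qquad(0\le k\le n).
\end{equation}

\begin{lemma}\label{lem-compare}
Let $\|v\|_\vartheta\le1$ and let $\rho$ be a test function supported in $\bar B^u(x,1)$. Let $\cH$ be a $cs$-holonomy on $B^u(x,10)$ whose paths consist of a center arc followed by a stable arc, both of length at most $d$. For small $d$,
$$\Big|\int\rho\cdot v\circ f^n\,dm-\int\rho\circ\cH^{-1}\cdot v\circ f^n\,dm\Big|\le Cd^{\min(\alpha,\vartheta)/2}B_n .$$
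\end{lemma}

\begin{proof}
Put $L=\frac12\log(1/d)$, $\chi(t)=\min(1,\max(0,L-t))$ and $G_k=\prod_{j=0}^k\chi(S_jg)$. The $G_k$ decrease from $G_0=1$ to a limit $G_\infty$. We split $\rho$ according to
$$1=G_\infty+\sum_{k\ge1}\chi_k,\qquad\chi_k=G_{k-1}-G_k.$$

Points where $G_\infty>0$ are $L$-good. By \eqref{eq-good} and (M4), $\cH$ preserves $m$ on this set. So $\rho G_\infty$ contributes at most $Cd^{\vartheta/2}e^{-c\vartheta n}$ to the difference.

For $j\le k$, the function $S_jg\circ f^{-k}$ has Lipschitz constant at most $C\sigma^{k-j}$ along unstable leaves. Summing over $j$, we see that $\|(\rho\chi_k)\circ f^{-k}\|_b\le C$. On the support of $\chi_k$ we have $S_kg\ge L-1$. By Lemma~\ref{lem-LD}, the $1$-neighborhood of $f^k\supp(\rho\chi_k)$ therefore has measure at most $Ce^{kh}e^{-\alpha L-\gamma k}$. By (M2),
$$N(f^k\supp(\rho\chi_k))\le Ce^{kh}e^{-\alpha L-\gamma k}.$$
The holonomies $f^k\cH f^{-k}$ have bounded size, so the bounds on the norm and on $N$ also hold for $(\rho\chi_k)\circ\cH^{-1}$. By \eqref{eq-dec}, the term $\rho\chi_k$ contributes at most $Ce^{-\alpha L-\gamma k}A_{n-k}$ to each integral if $k\le n$. If $k>n$, it contributes at most $Ce^{-\alpha L-\gamma k}$, since this bounds the measure of its support. Summing over $k$ proves the lemma.
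\end{proof}

\begin{lemma}\label{lem-unif}
We have $A_n(v)\to0$, uniformly on compact sets of continuous functions $v$ on $\Lambda$ with $\int v\,d\mu=0$.
\end{lemma}

\begin{proof}
Since $A_n(v)\le C\sup|v|$, it suffices to treat a single H\"older function $v$. Then $B_n$ is bounded. By Lemma~\ref{lem-compare} and the compactness of $\Lambda$, up to an arbitrarily small error we need only consider functions $\rho$ of bounded norm supported in finitely many fixed unstable balls. These form a precompact set for the uniform norm. For each of them the integral tends to $0$, by Corollary~\ref{cor-bern} applied to its positive and negative parts.
\end{proof}

Now let $\|v\|_\vartheta\le1$ and $\int v\,d\mu=0$. We will average $v\circ f^n$ along unstable leaves in order to apply Lemma~\ref{lem-unif} to it. For $x,z$ in the same leaf, put
$$Q(x,z)=\max(0,1-d_u(x,z)),\qquad W(z)=\int Q(x,z)\,dm(x),\qquad\rho_x(z)=\frac{Q(x,z)}{W(z)},$$
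and define, for $x\in\Lambda$,
$$v_n(x)=\int\rho_x\cdot v\circ f^n\,dm .$$
The function $W$ is bounded above and below and is Lipschitz along unstable leaves, so $\|\rho_x\|_\sigma\le C$. It is continuous on $\Lambda$, by Lemma~\ref{lem-compare} with the constant observable and $n=0$. We check three properties of $v_n$.

First, the functions $v_n/B_n$ are bounded and equicontinuous, uniformly in $n$ and $v$. Indeed, $|v_n|\le CA_n$. If $x'$ is close to $x$ and $\cH$ is the local holonomy from the leaf of $x$ to that of $x'$, then $\rho_x\circ\cH^{-1}-\rho_{x'}$ is uniformly small and is bounded for $\|\cdot\|_\sigma$. As $b>\sigma$, it is small for $\|\cdot\|_b$. Now apply \eqref{eq-dec} with $k=0$ and Lemma~\ref{lem-compare}.

Second, $\int v_n\,d\mu=0$. Indeed, by Theorem~\ref{thm-reg}(a) the measure $dm(z)\,d\mu(x)$, on pairs with $d_u(x,z)\le1$, is symmetric. Since $\int\rho_x(z)\,dm(x)=1$, we get $\int v_n\,d\mu=\int v\circ f^n\,d\mu=0$.

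Third, for every test function $\rho$ and every $j\ge0$,
$$\Big|\int\rho\cdot v\circ f^{n+j}\,dm-\int\rho\cdot v_n\circ f^j\,dm\Big|\le Cb^jA_n .$$
To see this, put $R=\rho\circ f^{-j}$ and $R^*(z)=\int R(x)\rho_x(z)\,dm(x)$. The difference equals $e^{-jh}\int(R-R^*)\,v\circ f^n\,dm$. If $d_u(f^ky,f^kz)\le1$, then $|R(y)-R(z)|\le b^{j+k}$. The kernel $\rho_x(z)$ has integral $1$ in $x$ and is Lipschitz in $z$. Hence $\|R-R^*\|_b\le Cb^j$. The support of $R-R^*$ is covered by $O(e^{jh})$ unit balls, so \eqref{eq-dec} gives the bound.

These three properties and Lemma~\ref{lem-unif} give
$$A_{n+j}\le\eps_jB_n,$$
where $\eps_j\to0$ does not depend on $n$ or $v$. Let $e^{-\gamma'/2}\le q<1$ and $D\ge1$. If $A_i\le Dq^i$ for all $i\le n$, then $B_n\le C_2Dq^n$, with $C_2$ independent of $q$ and $D$. Fix $j$ with $C_2\eps_j\le1/2$, then $q$ with $q^j\ge1/2$, then $D$ with $A_i\le Dq^i$ for $i<j$. By induction, $A_n\le Dq^n$ for all $n$.

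Finally, split a H\"older function $w$ by a Lipschitz partition of unity subordinate to small boxes, and disintegrate $\mu$ along the $u$-plaques. This gives $|\int v\circ f^n\cdot w\,d\mu|\le C\|w\|_\vartheta A_n$. So $\mu$ is exponentially mixing. Applying this to $f^{-1}$ treats the MMEs with positive exponent. Together with Proposition~\ref{prop-rigid}, this completes the proof of Theorem~\ref{thm-class}. \qed

\section{Perturbing time-one maps}\label{s-flows}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Assume that $E^s\oplus E^u$ is not integrable. Every $f$ that is $C^1$-close to $\varphi^1$ is flow-type, with center flow orbit equivalent to $\varphi$, hence transitive (\cite[Proposition 6.1]{BFT} and \cite[Theorem 7.1]{HPS}). Rodriguez Hertz and Ures \cite[Theorems 1.1, 1.3 and 4.1]{RHU} proved that, in a smaller $C^1$-neighborhood, every $f$ is accessible and its unstable foliation has a unique minimal set. So Theorem~\ref{thm-class} applies, with $r=1$ in case (2).

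Assume now that $E^s\oplus E^u$ is integrable, and let $X$ generate the flow. The continuous $1$-form $\alpha$ with kernel $E^s\oplus E^u$ and $\alpha(X)=1$ is locally the differential of a $C^1$ function \cite{Pl}. Choose a smooth closed $1$-form $\alpha'$, arbitrarily $C^1$-small, such that $\alpha+\alpha'$ has periods in $\frac1N\ZZ$ for some integer $N\ge1$. Let $\psi$ be the flow of $X/(1+\alpha'(X))$. It is Anosov, and $\psi^1$ is $C^1$-close to $\varphi^1$. Integrating $N(\alpha+\alpha')$ gives a $C^1$ fibration $p:M\to\RR/\ZZ$ with $p\circ\psi^t=p+Nt$. So $\psi^1$ preserves each fiber of $p$, and its restrictions to the fibers are mutually conjugate Anosov diffeomorphisms.

For $k\ge1$ and small $\eps>0$, put $f(x)=\psi^{1+\eps\sin(2\pi kp(x))}(x)$. This is a diffeomorphism $C^1$-close to $\psi^1$. It projects to the circle map $s\mapsto s+N\eps\sin(2\pi ks)$, whose recurrent set consists of $2k$ hyperbolic fixed points. All invariant measures of $f$ are carried by the corresponding fibers, where $f=\psi^1$. These fibers have the same entropy, so each carries an MME of $f$. Its center exponent is $\log(1\pm2\pi kN\eps)\ne0$.
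\end{proof}

\begin{remark}
In Theorem~\ref{thm-main}, case (2) holds whenever $f$ has a hyperbolic periodic point, since in case (1) all center exponents vanish. A $C^1$-small perturbation along a compact center leaf creates such a point. So case (2) holds on an open and dense subset of $\mathcal U$.
\end{remark}

\begin{remark}
Neither hypothesis of Theorem~\ref{thm-class} can be dropped. The map $\psi^1$ above is degenerate and has uncountably many MMEs. A nontransitive Anosov flow has an attractor and a distinct repeller, both of positive entropy. After a time change that is constant near each basic set, both have entropy equal to that of the flow. The time-one map then has at least two MMEs, all nonhyperbolic.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).
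\bibitem{Bo} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972).
\bibitem{BCPT} J. Buzzi, S. Crovisier, M. Poletti, A. Tahzibi, work announced in talks by A. Tahzibi: \emph{Measures of maximal entropy for discretized Anosov flows}, IMJ-PRG, 12 December 2025; \emph{Transverse measures and entropy along unstable foliation of discretized Anosov flows}, Orsay, 28 May 2026.
\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.
\bibitem{BFT} J. Buzzi, T. Fisher, A. Tahzibi, \emph{A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows}, arXiv:1904.07821.
\bibitem{BSYY} J. Buzzi, Y. Shi, F. Yang, J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.
\bibitem{CPZ} V. Climenhaga, Y. Pesin, A. Zelerowicz, \emph{Equilibrium measures for some partially hyperbolic systems}, J. Mod. Dyn. 16 (2020).
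\bibitem{CP} S. Crovisier, M. Poletti, \emph{Invariance principle and non-compact center foliations}, arXiv:2210.14989.
\bibitem{DFPV} L. D\'iaz, T. Fisher, M. Pacifico, J. Vieitez, \emph{Entropy-expansiveness for partially hyperbolic diffeomorphisms}, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem{D} D. Dolgopyat, \emph{On dynamics of mostly contracting diffeomorphisms}, Comm. Math. Phys. 213 (2000).
\bibitem{GTY} S. Gan, Y. Tong, J. Yang, \emph{Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting, Part 1}, arXiv:2509.16981.
\bibitem{GM} N. Guelman, S. Martinchich, \emph{Uniqueness of minimal unstable lamination for discretized Anosov flows}, arXiv:2007.02088.
\bibitem{Ham} U. Hamenst\"adt, \emph{A new description of the Bowen--Margulis measure}, Ergodic Theory Dynam. Systems 9 (1989).
\bibitem{Has} B. Hasselblatt, \emph{A new construction of the Margulis measure for Anosov flows}, Ergodic Theory Dynam. Systems 9 (1989).
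\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{L} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"\i}, Publ. Math. IH\'ES 59 (1984).
\bibitem{LS} F. Ledrappier, J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I, II}, Ann. of Math. 122 (1985).
\bibitem{Ma} G. Margulis, \emph{Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. 4 (1970).
\bibitem{Mar} S. Martinchich, \emph{Global stability of discretized Anosov flows}, arXiv:2204.03825.
\bibitem{O} D. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale Univ. Press, 1974.
\bibitem{OW} D. Ornstein, B. Weiss, \emph{Geodesic flows are Bernoullian}, Israel J. Math. 14 (1973).
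\bibitem{Pl} J. Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972).
\bibitem{RHRHTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, \emph{Maximizing measures for partially hyperbolic systems with compact center leaves}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{RHU} J. Rodriguez Hertz, R. Ures, \emph{On the three-legged accessibility property}, arXiv:1805.03848.
\bibitem{Ti} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).
\bibitem{UVY} R. Ures, M. Viana, J. Yang, \emph{Maximal entropy measures of diffeomorphisms of circle fiber bundles}, J. Lond. Math. Soc. 103 (2021).
\end{thebibliography}

\end{document}
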